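\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[shortlabels]{enumitem}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ind}{Index}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Bounded area and index, unbounded topology]
{Minimal Hypersurfaces of Bounded Area and Index with Unbounded Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq8$. We show that, arbitrarily close to the round metric on $\Sp^{n+1}$, there is a smooth metric admitting a sequence of smooth closed embedded minimal hypersurfaces with bounded area, bounded Morse index, and unbounded Betti numbers. This confirms a conjecture of Song in every ambient dimension at least nine, and shows that Edelen's finiteness theorem in dimension eight is sharp. The proof resolves a circle of conical singularities by an oscillating area minimizer, and then applies a compactly supported deformation of the metric of the type used by Hong--Wang \cite{HW}.
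\end{abstract}

\maketitle

\section{Introduction}

Consider a closed Riemannian manifold $(X^{n+1},g)$ and a smooth, closed, connected, two-sided embedded minimal hypersurface $M\subset X$. Writing $\nu$ for its unit normal and $A$ for its second fundamental form, put
\begin{equation}\label{eq:Q}
V:=|A|^2+\Ric(\nu,\nu),\qquad Q(f):=\int_M\bigl(|\nabla f|^2-Vf^2\bigr).
\end{equation}
The Morse index $\Ind(M)$ is the index of $Q$, and $M$ is nondegenerate if $Q$ has no kernel. Variational constructions control area and index, so one would like to know whether these two quantities control the topology of $M$.

For $2\leq n\leq6$ they do. Building on the compactness theorem of Sharp \cite{Sharp}, Chodosh--Ketover--Maximo \cite{CKM} and Buzano--Sharp \cite{BS} showed that bounds on area and index allow only finitely many diffeomorphism types. Song \cite{Song} made this quantitative: if $\Area(M)\leq\Lambda$, then
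\begin{equation}\label{eq:song}
\sum_i b_i(M)\leq C(X,g,\Lambda)\bigl(1+\Ind(M)\bigr).
\end{equation}
For surfaces, Caniato \cite{Caniato} has recently bounded $b_1$ linearly by the sum of area and index. In the introduction of \cite{Song}, Song conjectured that \eqref{eq:song} has counterexamples in high dimensions.

The first dimension with singularities turned out to be better behaved than one might expect. Edelen \cite{Edelen} proved that the finiteness of diffeomorphism types still holds for $n=7$. His proof relies on the fact that limits have only isolated singularities, near which the degeneration is described by finitely many conical models. When $n\geq8$, a limit can be singular along a curve, and the way in which the singularity is resolved can vary along that curve. Simon \cite{SimonK} and Sz\'ekelyhidi \cite{Sz} exploited this freedom to construct singular minimal hypersurfaces with unexpected singular sets. To our knowledge, the finiteness question for smooth closed hypersurfaces has remained open for every $n\geq8$.

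We answer it in the negative, even under positive sectional curvature.

\begin{theorem}\label{thm:main}
Let $n\geq8$. Let $j=4$ if $n=8$, and let $2\leq j\leq n-2$ if $n\geq9$. There is $\Lambda=\Lambda(n)$ such that every $C^\infty$ neighborhood of the round metric on $\Sp^{n+1}$ contains a smooth metric $g$ with the following property. There are smooth, closed, connected, embedded, nondegenerate minimal hypersurfaces $M_k\subset(\Sp^{n+1},g)$, $k=1,2,\dots$, with
\begin{equation}
\Area(M_k)\leq\Lambda,\qquad \Ind(M_k)\leq\Lambda,\qquad b_j(M_k)\geq k-1 .
\end{equation}
The Betti number may be taken over any field.
\end{theorem}

The starting point is a minimal hypersurface $S$ of the round sphere which is singular along a great circle $\Gamma$ and is modeled there on $C\times\R$, where $C$ is a minimizing quadratic cone. Let $r$ be the distance to $\Gamma$ and $y$ the angle along $\Gamma$.

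The proof has three ingredients. First, in a fixed tube around $\Gamma$ we minimize area with boundary values displaced from $S$ by a small multiple of $\cos ky$. The cone $C$ has two smoothings, one on each side, and the minimizer alternates between them $2k$ times. Monotonicity in $y$ shows that it is smooth at the transitions as well.

Second, we glue the minimizer to $S$ and remove the error by changing the ambient metric. Here we use the idea of Hong--Wang \cite[Proposition~7.1]{HW}: the first two normal derivatives of the metric can be changed with compact support so as to alter $A$ while leaving the induced metric and the potential $V$ untouched. They altered the trace-free part of $A$ to obtain a stable hypersurface which is not totally geodesic. We alter the trace, by the deformation
\begin{equation*}
dt^2+g_t\ \longmapsto\ dt^2+e^{-2tH/n}g_t
\end{equation*}
near the hypersurface. This makes it minimal, and its index can still be computed in the round metric. The index bound then comes from integrating the identity $V=-\Delta\log u-|\nabla\log u|^2$ for a positive Jacobi function $u$.

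Third, we place infinitely many rotated copies of $S$ so that the singular circle of each has a neighborhood which no other copy enters. All the deformations can then be performed in a single smooth metric.

Together with the results quoted above, this determines the exact range of the finiteness theorem.

\begin{corollary}\label{cor:sharp}
Let $X^{n+1}$ be a closed connected smooth manifold, $n\geq2$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every smooth metric on $X$ and every $\Lambda$, the smooth, closed, connected, two-sided embedded minimal hypersurfaces with area and index at most $\Lambda$ have finitely many diffeomorphism types.
\item $n+1\leq8$.
\end{enumerate}
\end{corollary}

The conjecture of Schoen and Marques--Neves asserts that $b_1(M)\leq C\Ind(M)$ when $\Ric>0$; see \cite{ACS}. For $n\geq9$, Theorem~\ref{thm:main} shows that $b_1$ cannot be replaced there by any of $b_2,\dots,b_{n-2}$. We do not decide whether the linear rate in \eqref{eq:song} persists for $n=7$. Nor do we decide whether finiteness holds for $n\geq8$ for a fixed real analytic metric, or for closed stable hypersurfaces.

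Section~\ref{sec:model} describes the singular model. Section~\ref{sec:minimizers} locates the minimizers, and Section~\ref{sec:regularity} proves that they are smooth. Section~\ref{sec:deformation} contains the deformation and the index estimate. The proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:sharp} are completed in Section~\ref{sec:proof}.

\subsection*{AI disclosure}
This paper was written by an AI system.

\section{Hypersurface identities and the singular model}\label{sec:model}

Set $p=j-1$, $q=n-1-j$ and $d=p+q=n-2$. Thus either $p=q=3$, or $p,q\geq1$ and $d\geq7$. Unless otherwise indicated, constants depend only on $p$ and $q$. Write points of $\Sp^{n+1}\subset\R^{p+1}\times\R^{q+1}\times\mathbb C$ as $(x,x',z)$, with
\begin{equation*}
|x|=\sin r\cos\theta,\qquad |x'|=\sin r\sin\theta,\qquad z=e^{iy}\cos r,
\end{equation*}
where $r,\theta\in[0,\pi/2]$. The round metric is
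\begin{equation*}
g_0=dr^2+\sin^2r\,\bigl(d\theta^2+\cos^2\theta\,g_{\Sp^p}+\sin^2\theta\,g_{\Sp^q}\bigr)+\cos^2r\,dy^2 .
\end{equation*}
The group $G=O(p+1)\times O(q+1)$ fixes the circle $\Gamma=\{r=0\}$. Define
\begin{equation*}
S:=\{q|x|^2=p|x'|^2\}.
\end{equation*}
Away from $\Gamma$ this is the smooth hypersurface $\{\theta=\theta_0\}$, where $\tan^2\theta_0=q/p$.

When we rescale about a point of $\Gamma$, we dilate $r$ and $y$ and keep the angular variables. The limit space is $\R^{p+1}\times\R^{q+1}\times\R$ with coordinates $(x,x',y)$ and $r=|(x,x')|$. In it $S$ becomes $C\times\R$, where $C=\{q|x|^2=p|x'|^2\}\subset\R^n$.

We use the standard theory of perimeter minimizing sets \cite{Giusti}. Such sets are taken to be open, with boundary equal to the support of the perimeter measure. They are compact under smooth convergence of the metrics. The boundaries then converge as measures, locally in Hausdorff distance, and smoothly near regular points of the limit. Their singular sets have dimension at most $n-7$. We also use three maximum principles.
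\begin{enumerate}[label=\textup{(M\arabic*)}]
\item Suppose that an $n$-varifold in a smooth closed domain has nonnegative first variation under deformations into the domain. Then its support contains no boundary point at which the domain is strictly mean convex \cite{White}.
\item If the support of a stationary $n$-varifold lies on one side of a smooth connected minimal hypersurface and touches it, then it contains that hypersurface \cite{SW}.
\item If two locally perimeter minimizing sets are nested and their boundaries meet, then the boundary components through the meeting point coincide \cite{SimonMP}.
\end{enumerate}

Let $\alpha<\beta$ be the roots of $\lambda^2-(d+1)\lambda+2d$, and put $\sigma=7/2$. Since $d\geq6$,
\begin{equation}\label{eq:exponents}
2<\alpha\leq3<\sigma<4\leq\beta .
\end{equation}
For a function $v(r,y)$, let $|v|_*=|v|+r|Dv|+r^2|D^2v|$ and
\begin{equation*}
Lv:=\frac{\partial_r(\sin^{d+2}r\cos r\,v_r)}{\sin^dr\cos r}+\tan^2r\,v_{yy}+2d\,v .
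\end{equation*}

\begin{lemma}\label{lem:graph}
There are $r_1\in(0,1/2)$ and $0<\eta_0<\frac12\min\{\theta_0,\frac\pi2-\theta_0\}$ with the following property. Let $H_v$ be the mean curvature of the graph $\{\theta=\theta_0+v\}$, viewed as the boundary of $\{\theta<\theta_0+v\}$. At points where $r\leq r_1$ and $|v|_*\leq\eta_0$,
\begin{equation}\label{eq:graph}
-H_v\sin r=Lv+O(|v|_*^2).
\end{equation}
Moreover,
\begin{equation}\label{eq:super}
L(r^{-\sigma})\leq-\tfrac18r^{-\sigma}\qquad\text{for }0<r\leq r_1 .
\end{equation}
\end{lemma}

\begin{proof}
Put $W=\cos^p\theta\sin^q\theta$ and $J=(1+\sin^2r\,v_r^2+\tan^2r\,v_y^2)^{1/2}$. Up to a constant factor, the area of the graph is $\iint WJ\sin^dr\cos r\,dr\,dy$, with $W$ evaluated at $\theta_0+v$. Its first variation gives
\begin{equation*}
-H_v\sin r=\frac{\partial_r(WJ^{-1}\sin^{d+2}r\cos r\,v_r)}{W\sin^dr\cos r}
+\frac{\tan^2r}{W}\,\partial_y\Bigl(\frac{Wv_y}{J}\Bigr)-(\log W)'J .
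\end{equation*}
The right side is a smooth function of $(r,v,rDv,r^2D^2v)$ up to $r=0$. Since $(\log W)'(\theta_0)=0$ and $(\log W)''(\theta_0)=-2d$, the hypersurface $S$ is minimal and \eqref{eq:graph} holds. Finally,
\begin{equation*}
r^\sigma L(r^{-\sigma})=\sigma^2-(d+1)\sigma+2d+O(r^2)=\tfrac{35}4-\tfrac{3d}2+O(r^2),
\end{equation*}
and $\frac{35}4-\frac{3d}2\leq-\frac14$.
\end{proof}

\begin{lemma}\label{lem:jacobi}
For each integer $k\geq1$ there is a positive function $f_k$ on $(0,r_1]$ such that
\begin{equation*}
L(f_k\cos ky)=0,\qquad \lim_{r\to0}r^\alpha f_k=1,\qquad |f_k\cos ky|_*\leq C_kr^{-\alpha}.
\end{equation*}
\end{lemma}

\begin{proof}
The equation for $f_k$ is $(L-k^2\tan^2r)f_k=0$. It has a regular singular point at $0$ with exponents $-\alpha>-\beta$. The Frobenius solution for the larger exponent has the stated asymptotics. If it vanished somewhere in $(0,r_1]$, then $r^\sigma f_k$ would have a positive interior maximum $m$ before the first zero. At that point
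\begin{equation*}
0=(L-k^2\tan^2r)f_k\leq m(L-k^2\tan^2r)r^{-\sigma}<0,
\end{equation*}
which is absurd.
\end{proof}

The cone $C$ is area minimizing \cite{BDG,Lawson}, and in fact strictly minimizing \cite{HS,Lin}; see also \cite{ES}. By Hardt--Simon \cite[Theorems~2.1 and 3.2]{HS}, each component of $\R^n\setminus C$ is foliated by the dilations of one smooth, connected, $G$-invariant, area minimizing hypersurface. This hypersurface meets each ray of the component once, and along it $r^\alpha|\theta-\theta_0|$ tends to a positive limit as $r\to\infty$. Hence there is a continuous function
\begin{equation}\label{eq:Phi}
\Phi=r^\alpha\phi(\theta),\qquad \lim_{\theta\to\theta_0}\frac{\phi(\theta)}{\theta-\theta_0}=1,
\end{equation}
whose level sets are $C$ and these leaves. The function $\phi$ has the sign of $\theta-\theta_0$. We regard $\Phi$ as a function on $\R^{n+1}$ independent of $y$. The sets $\{\Phi<c\}$ and $\{\Phi>c\}$ are connected and locally perimeter minimizing, and $\{\Phi=c\}$ is smooth for $c\neq0$.

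The next lemma is an elementary relative of the Liouville theorem of Edelen--Sz\'ekelyhidi \cite{ESz}.

\begin{lemma}\label{lem:liouville}
Let $F\subset\R^{n+1}$ be locally perimeter minimizing. Suppose that, for some $c\in\R$ and $B>0$,
\begin{equation*}
|\theta-\theta_0-cr^{-\alpha}|\leq Br^{-\sigma}\qquad\text{on }\partial F\cap\{r>B\}.
\end{equation*}
Then $\partial F\subset\{\Phi=c\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:exponents} and \eqref{eq:Phi}, $\Phi\to c$ on $\partial F$ as $r\to\infty$, uniformly in $y$. In particular, $\Phi$ is bounded on $\partial F$. Suppose that $m:=\sup_{\partial F}\Phi>c$. Then $r$ is bounded along a maximizing sequence. After translating in $y$ and passing to a limit, we may assume that the supremum is attained.

The connected set $\{\Phi>m\}$ misses $\partial F$, so it lies in $F$ or in its complement. By (M3), $\partial F$ contains $\{\Phi=m\}$. This contradicts $\Phi\to c$. The infimum is treated in the same way.
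\end{proof}

\section{Minimizers near the singular circle}\label{sec:minimizers}

Let $0<r_0\leq r_1$ and $T=\{r<r_0\}$. We call $(w,\mu)$ \emph{admissible} if $w=w(r,y)$ and $\mu>0$ satisfy
\begin{equation*}
Lw=0,\qquad |w|_*\leq\mu r^{-\alpha}\quad\text{for }0<r\leq r_0,\qquad \mu r_0^{-\alpha}\leq\eta_0 .
\end{equation*}
A \emph{minimizer} for $w$ is a set $E$ of least perimeter in $\{r<2r_0\}$ among those which agree with
\begin{equation*}
E_0:=\{\theta<\theta_0+w(r_0,y)\}
\end{equation*}
on $\{r_0<r<2r_0\}$. Minimizers exist by the direct method. Let $\Sigma$ be the closure of $\partial E\cap T$, and let $\mathcal B=\partial E_0\cap\partial T$.

The mean curvature of $\partial T$ is $(n-1)\cot r_0-\tan r_0>0$. Near a point of $\partial T\setminus\mathcal B$, the boundary $\partial E$ lies in $\overline T$, and deformations into $\overline T$ give competitors. Thus (M1) shows that $\partial E\cap\partial T\subset\mathcal B$. It follows that $\Sigma\setminus\mathcal B$ is the support of a stationary varifold in $\Sp^{n+1}\setminus\mathcal B$. Comparison with $E\cup(B_s\cap T)$ gives $\Area(\Sigma\cap B_s)\leq Cs^n$ for every ball $B_s$.

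\begin{lemma}\label{lem:comparison}
There is $\eta\in(0,\eta_0)$, independent of $r_0$, with the following property. Let $(w,\mu)$ be admissible and $0<\rho\leq r_0$. If $\mu\rho^{-\alpha}\leq\eta$ and $|\theta-\theta_0|\leq\eta$ on $\Sigma\cap\{r\geq\rho\}$, then
\begin{equation}\label{eq:comparison}
|\theta-\theta_0-w|\leq2\eta\,(\rho/r)^\sigma\qquad\text{on }\Sigma\cap\{r\geq\rho\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $m$ be the maximum of $r^\sigma(\theta-\theta_0-w)$ on $\Sigma\cap\{r\geq\rho\}$, and suppose that $m>2\eta\rho^\sigma$. The function is at most $2\eta\rho^\sigma$ where $r=\rho$, and it vanishes where $r=r_0$. So the maximum is attained at a point with $\rho<r<r_0$. There $\Sigma$ touches the graph of $v=w+mr^{-\sigma}$ from the side $\{\theta\leq\theta_0+v\}$.

At this point $mr^{-\sigma}\leq2\eta$. Since $2\alpha>\sigma$, we also have
\begin{equation*}
|w|_*^2\leq\eta^2(\rho/r)^{2\alpha}\leq\eta\,mr^{-\sigma}.
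\end{equation*}
Hence $|v|_*^2\leq C\eta\,mr^{-\sigma}\leq2C\eta^2$. For small $\eta$, Lemma~\ref{lem:graph} applies and gives
\begin{equation*}
-H_v\sin r\leq\bigl(-\tfrac18+C'\eta\bigr)mr^{-\sigma}<0 .
\end{equation*}
This contradicts (M1). The lower bound follows in the same way from the graphs of $w-mr^{-\sigma}$.
\end{proof}

We next show that the hypothesis of Lemma~\ref{lem:comparison} holds down to the natural scale $\mu^{1/\alpha}$.

\begin{proposition}\label{prop:neck}
There are $r_0\in(0,r_1]$ and $K>0$ with the following property. If $(w,\mu)$ is admissible and $\rho:=K\mu^{1/\alpha}\leq r_0$, then every minimizer satisfies $|\theta-\theta_0|\leq\eta$ on $\Sigma\cap\{r\geq\rho\}$, and \eqref{eq:comparison} holds.
\end{proposition}

\begin{proof}
It suffices to prove the first assertion, since we may then enlarge $K$ so that $K^{-\alpha}\leq\eta$. Suppose that it fails for every $r_0$ and $K$. We obtain tube radii $R_i\to0$, admissible pairs $(w_i,\mu_i)$, and minimizers such that
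\begin{equation*}
\rho_i:=\max\{r(\xi):\xi\in\Sigma_i,\ |\theta(\xi)-\theta_0|\geq\eta\}\geq i\mu_i^{1/\alpha}.
\end{equation*}
Thus $\rho_i\leq R_i$ and $\mu_i\rho_i^{-\alpha}\to0$. Pass to a subsequence along which $R_i/\rho_i\to R\in[1,\infty]$.

\smallskip
\noindent\emph{Case 1: $R=\infty$.}
Apply Lemma~\ref{lem:comparison} with $\rho=2\rho_i$. Rescale by $\rho_i^{-1}$ about the point of $\Gamma$ nearest to a point realizing $\rho_i$. A subsequence converges to a locally perimeter minimizing set $F\subset\R^{n+1}$ with
\begin{equation*}
|\theta-\theta_0|\leq2\eta\,(2/r)^\sigma\qquad\text{on }\partial F\cap\{r>2\}.
\end{equation*}
Lemma~\ref{lem:liouville} gives $\partial F\subset C\times\R$. But $\partial F$ contains a point with $r=1$ and $|\theta-\theta_0|\geq\eta$, a contradiction.

\smallskip
\noindent\emph{Case 2: $R<\infty$.}
Rescale by $\rho_i^{-1}$ about the point of $\Gamma$ nearest to a maximum point of $|r^\alpha\phi(\theta)|$ on $\Sigma_i$. Because $\mu_iR_i^{-\alpha}\to0$, the rescaled boundaries $\mathcal B_i$ converge to
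\begin{equation*}
\mathcal B_\infty=(C\cap\{r=R\})\times\R .
\end{equation*}
By the area bound and the monotonicity formula, a subsequence of the rescaled $\Sigma_i$ converges to a stationary varifold in $\R^{n+1}\setminus\mathcal B_\infty$, with local Hausdorff convergence of the supports.

The limit support $Z$ lies in $\{r\leq R\}$. On $Z$ the function $|\Phi|$ attains a maximum $m$, and $m\geq\min_{|\theta-\theta_0|\geq\eta}|\phi|>0$. Thus $Z$ touches one of the smooth hypersurfaces $\{\Phi=\pm m\}$ from one side. That hypersurface is disjoint from $\mathcal B_\infty$, so (M2) shows that it is contained in $Z$. This is impossible, since $r$ is unbounded on it.
\end{proof}

From now on $r_0$ is fixed as in Proposition~\ref{prop:neck}. It does not depend on the integer $k\geq1$, which we now choose. For small $\eps>0$, take
\begin{equation*}
w=\eps f_k\cos ky,\qquad \mu=C_k\eps,\qquad \ell:=\eps^{1/\alpha}.
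\end{equation*}
Unions of two minimizers and $L^1$ limits of minimizers are again minimizers. Hence there is a largest one, denoted $E_\eps$, and we write $\Sigma_\eps$ for the corresponding hypersurface. Being the largest, $E_\eps$ is invariant under $G$, under $y\mapsto-y$, and under $y\mapsto y+2\pi/k$.

By Proposition~\ref{prop:neck}, there is $B=B(k)$ such that
\begin{equation}\label{eq:asymptotic}
|\theta-\theta_0|\leq\eta,\qquad |\theta-\theta_0-\eps f_k\cos ky|\leq B(\ell/r)^\sigma
\end{equation}
on $\Sigma_\eps\cap\{r\geq B\ell\}$. By connectedness and the boundary condition,
\begin{equation}\label{eq:sides}
\begin{split}
\{\theta<\theta_0-\eta,\ r\geq B\ell\}\cap T&\subset E_\eps,\\
\{\theta>\theta_0+\eta,\ r\geq B\ell\}\cap T&\subset T\setminus\overline{E_\eps}.
\end{split}
\end{equation}
Consequently, as $\eps\to0$, the sets $E_\eps$ converge to $\{\theta<\theta_0\}$. Thus $\Sigma_\eps\to S$ as measures in $T$, and smoothly with multiplicity one on compact subsets of $T\setminus\Gamma$.

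\begin{lemma}\label{lem:alternation}
For all sufficiently small $\eps$, the hypersurface $\Sigma_\eps$ is smooth at its points with $r\leq B\ell$ and $ky\in\pi\Z$. Moreover,
\begin{equation}\label{eq:alternation}
\begin{split}
\{x'=0,\ ky\in2\pi\Z\}\cap T&\subset E_\eps,\\
\{x=0,\ ky\in\pi+2\pi\Z\}\cap T&\subset T\setminus\overline{E_\eps}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Rescale by $\ell^{-1}$ about the point $y=0$ of $\Gamma$. The function $\eps f_k\cos ky$ then converges to $r^{-\alpha}$. By \eqref{eq:asymptotic}, any subsequential limit $F$ of $E_\eps$ satisfies the hypothesis of Lemma~\ref{lem:liouville} with $c=1$. Together with \eqref{eq:sides}, this gives $F=\{\Phi<1\}$.

The boundary of $F$ is smooth, so the convergence is smooth. Also $\{x'=0\}\subset\{\Phi\leq0\}\subset F$. This proves the assertions at $y=0$ for $r\leq B\ell$. The rest of the first inclusion at $y=0$ follows from \eqref{eq:sides}.

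At $y=\pi/k$ the limit is $\{\Phi<-1\}$, whose closure misses $\{x=0\}$, and the same reasoning applies. Periodicity gives the remaining values of $y$.
\end{proof}

\section{Regularity from monotonicity}\label{sec:regularity}

The rescaling in Lemma~\ref{lem:alternation} gives no regularity near the zeros of $\cos ky$, where $\Sigma_\eps$ must cross $\Gamma$. We treat these regions by showing that $E_\eps$ is monotone in $y$. The argument is a polarization, as in \cite{BrS}. Throughout this section, $\eps$ is fixed and small enough for Lemma~\ref{lem:alternation}.

\begin{lemma}\label{lem:monotone}
The characteristic function of $E_\eps$ is nonincreasing in $y$ for $0<y<\pi/k$.
\end{lemma}

\begin{proof}
Write $E=E_\eps$, and let $\mathcal P$ denote perimeter in $\{r<2r_0\}$. For $c\in(0,\pi/k)$, let $\iota$ be the reflection $y\mapsto2c-y$ and put
\begin{equation*}
U=\{\sin k(c-y)>0\},\qquad
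F=\bigl((E\cup\iota E)\cap U\bigr)\cup\bigl((E\cap\iota E)\cap\iota U\bigr).
\end{equation*}
We have $f_k(r_0)>0$ and
\begin{equation*}
\cos ky-\cos k(2c-y)=2\sin kc\,\sin k(c-y).
\end{equation*}
Therefore $F$ agrees with $E_0$ outside $T$.

For all but countably many $c$, the perimeter measure of $E$ vanishes on $\partial U$. On each component of $\partial U$, the map $\iota$ shifts $y$ by a multiple of $2\pi/k$. By periodicity, $E$ and $\iota E$ have the same trace there, so $F$ has no perimeter on $\partial U$. Since $E\cap\iota E$ is invariant under $\iota$,
\begin{align*}
\mathcal P(F)&=\mathcal P(E\cup\iota E;U)+\mathcal P(E\cap\iota E;U)\\
&\leq\mathcal P(E;U)+\mathcal P(\iota E;U)=\mathcal P(E).
\end{align*}
Hence $F$ is a minimizer, so $F\subset E$. In other words, $\iota E\cap U\subset E$ up to a null set. Taking $c=(y_1+y_2)/2$ for $0<y_1<y_2<\pi/k$ proves the lemma.
\end{proof}

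We recall a classical fact about monotone cones.

\begin{lemma}\label{lem:cone}
A perimeter minimizing cone in $\R^{n+1}$ which is monotone in $y$ is either a half-space or invariant under translation in $y$.
\end{lemma}

\begin{proof}
The regular part of its boundary is connected \cite{BG}. On the regular part of the link, $u=\langle\nu,\partial_y\rangle$ is bounded, has a sign, and satisfies $\Delta u=-|A|^2u$. The link is compact, and its singular set has codimension at least seven and hence zero capacity. Bounded superharmonic functions on its regular part are therefore constant. Thus either $u\equiv0$ or $A\equiv0$.
\end{proof}

\begin{proposition}\label{prop:smooth}
The hypersurface $\Sigma_\eps\cap T$ is smooth.
\end{proposition}

\begin{proof}
The singular set is $G$-invariant and has dimension at most $n-7$. It therefore misses the principal orbits, which have dimension $n-2$. So a singular point $\xi$ has $x=0$ or $x'=0$, and by \eqref{eq:asymptotic} it has $r<B\ell$. By Lemma~\ref{lem:alternation} and symmetry, we may assume that $0<y(\xi)<\pi/k$. Lemmas~\ref{lem:monotone} and~\ref{lem:cone} then show that every tangent cone at $\xi$ is invariant under translation in $y$.

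\smallskip
\noindent\emph{Case 1: $\xi\notin\Gamma$.}
Suppose that $x'=0$ and $x\neq0$; the other possibility is symmetric. A tangent cone is invariant under the stabilizer $O(q+1)$, and under translations tangent to the orbit $\Sp^p$. Hence it is the product of $\R^{p+1}$ with an $O(q+1)$-invariant minimal cone in $\R^{q+1}\times\R$. The link of the latter is a union of parallel spheres in $\Sp^{q+1}$, and only the equator is minimal. The tangent cone is thus a hyperplane, so $\xi$ is regular, a contradiction.

\smallskip
\noindent\emph{Case 2: $\xi\in\Gamma$.}
The only $G$-invariant minimal cone of dimension $n-1$ in $\R^n$ is $C$. So the rescalings of $\Sigma_\eps$ about $\xi$ converge to $C\times\R$, smoothly away from the axis. Let $\nu$ be the outer normal of $E_\eps$. By Lemma~\ref{lem:monotone} and Case~1,
\begin{equation*}
u:=\langle\nu,\partial_y\rangle
\end{equation*}
is a $G$-invariant Jacobi function on the smooth hypersurface
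\begin{equation*}
\Sigma':=\Sigma_\eps\cap\{0<r<r_0,\ 0<y<\pi/k\},
\end{equation*}
and $0\leq u\leq1$. For small $s$, there is exactly one orbit in $\Sigma'$ with $r=s$ and $y=y(\xi)$. Let $m(s)$ be the value of $u$ on it.

We first check that $m(s)>0$ for small $s$. By the strong maximum principle, $\{u=0\}$ is open and closed in $\Sigma'$. The field $\partial_y$ is tangent to this set, so it is a union of full segments $\{0<y<\pi/k\}$ with the other coordinates fixed. If $m(s_i)=0$ for some sequence $s_i\to0$, then $\Sigma_\eps$ would contain the arc $0\leq y\leq\pi/k$ of $\Gamma$. This contradicts \eqref{eq:alternation}.

We now show that $m$ is unbounded. Let $U>0$ be a $G$-invariant Jacobi function on $(C\setminus\{0\})\times\R$ with $U(1,0)=1$, written in the variables $(r,y)$. It satisfies
\begin{equation*}
U_{rr}+\frac drU_r+U_{yy}+\frac d{r^2}U=0 .
\end{equation*}
Hence $h=r^{\alpha-1}U$ satisfies
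\begin{equation*}
h_{rr}+\frac Nrh_r+h_{yy}=0,\qquad N=1+\beta-\alpha\geq2 .
\end{equation*}
The Harnack inequality gives $h(1,y)\geq c_0$ for $|y|\leq2$, where $c_0>0$ does not depend on $U$. For each $\delta>0$, the function
\begin{equation*}
\frac{c_0}2\Bigl(1-y^2+\frac{r^2}{N+1}\Bigr)-\delta r^{1-N}
\end{equation*}
solves the same equation on $(0,1]\times[-2,2]$. It is at most $c_0$ where $r=1$, and it is negative where $|y|=2$ and near $r=0$. So it lies below $h$. Letting $\delta\to0$, we obtain
\begin{equation*}
U(r,0)\geq\tfrac12c_0r^{1-\alpha}\qquad\text{for }0<r\leq1 .
\end{equation*}

Fix $\tau\in(0,1)$ with $\frac12c_0\tau^{1-\alpha}>2$. By the Harnack inequality, along any sequence $s\to0$ the rescalings of $u/m(s)$ subconverge to such a function $U$. It follows that $m(\tau s)\geq2m(s)$ for all small $s$. This contradicts $0<m\leq1$.
\end{proof}

\section{The metric deformation and the index estimate}\label{sec:deformation}

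The following is the variant of \cite[Proposition~7.1]{HW} that we need. For a hypersurface which is not necessarily minimal, we still define $V$ and $Q$ by \eqref{eq:Q}.

\begin{lemma}\label{lem:deformation}
Let $M$ be a two-sided embedded hypersurface whose mean curvature $H$ has compact support in an open set $O\subset M$. Suppose that the ambient metric is $dt^2+g_t$ on an embedded Fermi collar $O\times(-\delta,\delta)$ which meets $M$ only in $\{t=0\}$. Let $\varphi\in C_c^\infty(O)$, let $\zeta\in C_c^\infty((-\delta,\delta))$ equal one near $0$, and set
\begin{equation}\label{eq:deformation}
g'=dt^2+e^{2\psi}g_t,\qquad \psi=\frac{\zeta(t)}n\Bigl(-tH+\frac{t^2}2\varphi\Bigr).
\end{equation}
Leave the metric unchanged outside the collar. Then $M$ is minimal for $g'$, its induced metric is unchanged, and its potential is $V-\varphi$.
\end{lemma}

\begin{proof}
The induced metric is unchanged because $\psi=0$ at $t=0$. For any metric of the form $dt^2+g_t$, the slices have mean curvature $H_t=\frac12\operatorname{tr}_{g_t}\partial_tg_t$, and the Riccati equation gives $V=-\partial_tH_t|_{t=0}$. For $g'$, the function $H_t$ is replaced by $H_t+n\,\partial_t\psi$. At $t=0$ we have $n\,\partial_t\psi=-H$ and $n\,\partial_t^2\psi=\varphi$, which proves the lemma.
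\end{proof}

Fix $k\geq1$ and $0<s<r_0/8$. For small $\eps$, the part of $\Sigma_\eps$ in $\{s/8\leq r\leq r_0/2\}$ is a graph $\{\theta=\theta_0+v_\eps\}$, and $v_\eps\to0$ in $C^\infty$. Choose a cutoff $\chi(r)$, with values in $[0,1]$, which equals one for $r\leq s/2$ and vanishes for $r\geq3s/4$. Define
\begin{equation}\label{eq:gluing}
\Omega_\eps:=\bigl(E_\eps\cap\{r\leq s/2\}\bigr)\cup\{\theta<\theta_0+\chi v_\eps,\ r\geq s/2\},
\qquad N_\eps:=\partial\Omega_\eps .
\end{equation}
By Proposition~\ref{prop:smooth}, $N_\eps$ is a smooth closed embedded hypersurface. It equals $S$ in $\{r\geq3s/4\}$. Its mean curvature is supported in $\{s/2\leq r\leq3s/4\}$ and tends to zero in $C^\infty$.

Let $Q_\eps$ be the form \eqref{eq:Q} of $N_\eps$, computed in the round metric, so that $V=|A|^2+n$.

\begin{proposition}\label{prop:index}
There is $I_0$, independent of $k$ and $s$, such that $Q_\eps$ has index at most $I_0$ for all sufficiently small $\eps$.
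\end{proposition}

\begin{proof}
We first show that $Q_\eps\geq0$ on functions compactly supported in $\{r<r_0/2\}$. The hypersurface $\Sigma_\eps\cap T$ is stable. It has no compact components, since $V>0$. By \cite{FCS}, it carries a positive Jacobi function $u_\eps$.

The region $Y_\eps=\Sigma_\eps\cap\{s/2\leq r\leq r_0/2\}$ is connected and converges smoothly as $\eps\to0$. After normalization, the Harnack inequality bounds $u_\eps$, $u_\eps^{-1}$ and $|\nabla u_\eps|$ on $Y_\eps$ independently of $\eps$. Let $f$ be compactly supported in $\{r<r_0/2\}$. The Poincar\'e inequality for functions vanishing on the outer boundary of $Y_\eps$ gives
\begin{equation}\label{eq:coercive}
Q_{\Sigma_\eps}(f)=\int_{\Sigma_\eps}u_\eps^2\,|\nabla(f/u_\eps)|^2\geq c\,\|f\|_{H^1(Y_\eps)}^2,
\end{equation}
with $c>0$ independent of $\eps$.

Identify $N_\eps$ with $\Sigma_\eps$ in $\{r\leq r_0/2\}$ by moving in the $\theta$ direction. The induced metrics and the potentials agree outside $Y_\eps$, and differ by $o(1)$ on $Y_\eps$. Hence
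\begin{equation*}
|Q_\eps(f)-Q_{\Sigma_\eps}(f)|\leq o(1)\,\|f\|_{H^1(Y_\eps)}^2 .
\end{equation*}
By \eqref{eq:coercive}, $Q_\eps(f)\geq0$ when $\eps$ is small.

It follows, again by \cite{FCS}, that there is $u>0$ on $N_\eps\cap\{r<r_0/2\}$ with $\Delta u+Vu=0$. In $\{r>r_0/8\}$ the hypersurface $N_\eps$ is exactly $S$. The Harnack inequality and interior estimates on $S$ therefore give
\begin{equation*}
|\nabla\log u|\leq C_0\qquad\text{on }Z:=S\cap\{r=r_0/4\},
\end{equation*}
where $C_0$ is independent of $k$, $s$ and $\eps$.

Let $D=N_\eps\cap\{r\leq r_0/4\}$, and let $f$ be any smooth function on $N_\eps$. Integrating $V=-\Delta\log u-|\nabla\log u|^2$ against $f^2$, we find
\begin{equation*}
\int_D\bigl(|\nabla f|^2-Vf^2\bigr)=\int_D|\nabla f-f\nabla\log u|^2+\int_Zf^2\,\partial_r\log u .
\end{equation*}
Thus
\begin{equation}\label{eq:robin}
Q_\eps(f)\geq\int_{S\cap\{r\geq r_0/4\}}\bigl(|\nabla f|^2-Vf^2\bigr)-C_0\int_Zf^2 .
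\end{equation}
The right side is a fixed Robin form on a smooth compact manifold with boundary, so it has finite index $I_0$. If $Q_\eps$ is negative definite on a subspace, then \eqref{eq:robin} shows that restriction to $S\cap\{r\geq r_0/4\}$ is injective on that subspace, and that the Robin form is negative definite on the image. This proves the proposition.
\end{proof}

\begin{proposition}\label{prop:surgery}
Let $k\geq1$ and $0<s<r_0/8$, and let $\mathcal U$ be a $C^\infty$ neighborhood of $g_0$. For all sufficiently small $\eps$, there is $g'\in\mathcal U$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $g'=g_0$ outside a compact subset of $\{r<s\}$;
\item $N_\eps$ is connected, and is minimal and nondegenerate for $g'$;
\item $\Area_{g'}(N_\eps)\leq\Area(S)+1$ and $\Ind_{g'}(N_\eps)\leq I_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $O=N_\eps\cap\{s/4<r<7s/8\}$. Since $N_\eps\to S$ smoothly away from $\Gamma$, there is a collar of $O$ as in Lemma~\ref{lem:deformation} which lies in $\{r<s\}$ and has width independent of $\eps$. Apply that lemma, first with $\varphi=0$. As $H\to0$ in $C^\infty$, the resulting metrics converge smoothly to $g_0$. For small $\eps$ they lie in the interior of $\mathcal U$ and have positive Ricci curvature, so $N_\eps$ is connected by Frankel's theorem \cite{Frankel}.

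The induced metric and the potential are unchanged. Hence the second variation is $Q_\eps$, whose index is at most $I_0$. The area is also unchanged, and it tends to $\Area(S)$.

Now fix $\eps$, and take instead a small $\varphi\geq0$ which is not identically zero. The second variation becomes $Q_\eps(f)+\int\varphi f^2$. For small $\varphi$, this form is still negative definite on the negative eigenspace of $Q_\eps$. It is positive definite on the orthogonal complement, because a nonzero element of the kernel of $Q_\eps$ cannot vanish on an open set. So it is nondegenerate, with the same index as $Q_\eps$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first extract the topology from \eqref{eq:alternation}.

\begin{lemma}\label{lem:betti}
For all sufficiently small $\eps$, we have $b_{p+1}(N_\eps)\geq k-1$ over any field.
\end{lemma}

\begin{proof}
Let $Y_+$ be the union of the $k$ closed rays in $\mathbb C$ with $ky\in2\pi\Z$, and let $Y_-$ be the union of the $k$ closed rays with $ky\in\pi+2\pi\Z$. Define subsets of $\Sp^{n+1}$ by
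\begin{equation*}
P_+=\{x'=0,\ z\in Y_+\},\qquad P_-=\{x=0,\ z\in Y_-\}.
\end{equation*}
By \eqref{eq:alternation} and \eqref{eq:gluing},
\begin{equation*}
P_+\subset\Omega_\eps\subset\overline{\Omega_\eps}\subset\Sp^{n+1}\setminus P_- .
\end{equation*}
The set $P_+$ consists of $k$ hemispheres of dimension $p+1$ glued along their common boundary. Thus $b_{p+1}(P_+)=k-1$.

Define a continuous map $h:\mathbb C\to Y_+$ by
\begin{equation*}
h\bigl(te^{i(2\pi m/k+\gamma)}\bigr)=t\cos(k\gamma/2)\,e^{2\pi im/k},
\qquad t\geq0,\quad m\in\Z,\quad|\gamma|\leq\pi/k .
\end{equation*}
It is the identity on $Y_+$, and $h^{-1}(0)=Y_-$. Hence
\begin{equation*}
(x,x',z)\longmapsto\frac{(x,0,h(z))}{|(x,0,h(z))|}
\end{equation*}
is a retraction of $\Sp^{n+1}\setminus P_-$ onto $P_+$. It follows that $b_{p+1}(\overline{\Omega_\eps})\geq k-1$.

Finally, $H_{p+1}(\Sp^{n+1})=0$. The Mayer--Vietoris sequence for the two sides of $N_\eps$ therefore shows that $H_{p+1}(N_\eps)\to H_{p+1}(\overline{\Omega_\eps})$ is onto.
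\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $p\geq1$, we may identify the first two coordinates of $x$ with a complex number $a$. Consider the one-parameter group of rotations
\begin{equation*}
R_t:(a,z)\longmapsto(a\cos t+z\sin t,\ -a\sin t+z\cos t),
\end{equation*}
which fix the remaining coordinates. On $R_t\Gamma$ we have $x'=0$ and $|x|=|\sin t|$. The Lipschitz function $\sqrt q\,|x|-\sqrt p\,|x'|$ vanishes on $S$. Hence there is $c>0$ with
\begin{equation*}
\dist(R_t\Gamma,S)\geq c|t|\qquad\text{for }|t|\leq1/2 .
\end{equation*}
Put $t_k=2^{-k}$, $S_k=R_{t_k}S$ and $\Gamma_k=R_{t_k}\Gamma$. For $i\neq k$, the group property gives
\begin{equation}\label{eq:separation}
\dist(\Gamma_k,S_i)\geq c\,|t_k-t_i|\geq\tfrac c2\max\{t_i,t_k\}.
\end{equation}
Let $s_k=\min\{c/5,r_0/8\}\,t_k$, and let $U_k$ be the tube of radius $s_k$ around $\Gamma_k$. Since $\Gamma_i\subset S_i$, it follows from \eqref{eq:separation} that
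\begin{equation}\label{eq:disjoint}
U_k\cap(S_i\cup U_i)=\emptyset\qquad\text{whenever }i\neq k .
\end{equation}

Fix an integer $m\geq2$ and a small $\delta>0$. For each $k$, apply Proposition~\ref{prop:surgery} and Lemma~\ref{lem:betti} with $s=s_k$, and rotate the result by $R_{t_k}$. We obtain a metric $g_0+\gamma_k$ and a hypersurface $M_k\subset S_k\cup U_k$, where
\begin{equation*}
\operatorname{supp}\gamma_k\Subset U_k,\qquad \|\gamma_k\|_{C^{m+k}}\leq2^{-k}\delta .
\end{equation*}
The series
\begin{equation*}
g:=g_0+\sum_{k\geq1}\gamma_k
\end{equation*}
converges in $C^\infty$, and $\|g-g_0\|_{C^m}\leq\delta$.

By \eqref{eq:disjoint}, each $\gamma_i$ with $i\neq k$ vanishes near $M_k$. So $g$ and $g_0+\gamma_k$ agree to infinite order along $M_k$. Thus every $M_k$ is a smooth, closed, connected, embedded, nondegenerate minimal hypersurface of $(\Sp^{n+1},g)$, and
\begin{equation*}
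\Area(M_k)\leq\Area(S)+1,\qquad \Ind(M_k)\leq I_0,\qquad b_j(M_k)\geq k-1 .
\end{equation*}
For given $n$ there are only finitely many choices of $j$, so the bounds can be taken to depend on $n$ alone. Since $m$ and $\delta$ were arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
The implication (ii)$\Rightarrow$(i) is due to \cite{CKM,BS} for $n\leq6$ and to \cite{Edelen} for $n=7$.

Suppose that $n\geq8$. Choose a point $o\in\Sp^{n+1}$ with $x=0$ and $z=0$. It is fixed by every $R_t$, and it lies at positive distance from $S\cup\overline T$. Hence some ball around $o$ misses all the hypersurfaces $M_k$. Form the connected sum with $X$ inside this ball, and extend the metric $g$ arbitrarily. This gives a smooth metric on $X\#\Sp^{n+1}\cong X$ for which (i) fails.
\end{proof}

\begin{thebibliography}{CKM17}

\bibitem[ACS18]{ACS}
L.~Ambrozio, A.~Carlotto, and B.~Sharp, \emph{Comparing the Morse index and the first Betti number of minimal hypersurfaces}, J. Differential Geom. \textbf{108} (2018), 379--410.

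\bibitem[BDG69]{BDG}
E.~Bombieri, E.~De~Giorgi, and E.~Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969), 243--268.

\bibitem[BG72]{BG}
E.~Bombieri and E.~Giusti, \emph{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. \textbf{15} (1972), 24--46.

\bibitem[BS00]{BrS}
F.~Brock and A.~Yu. Solynin, \emph{An approach to symmetrization via polarization}, Trans. Amer. Math. Soc. \textbf{352} (2000), 1759--1796.

\bibitem[BS18]{BS}
R.~Buzano and B.~Sharp, \emph{Qualitative and quantitative estimates for minimal hypersurfaces with bounded index and area}, Trans. Amer. Math. Soc. \textbf{370} (2018), 4373--4399.

\bibitem[Can26]{Caniato}
R.~Caniato, \emph{Topology, Morse index, and area of minimal surfaces in three-manifolds}, 2026, arXiv:2609.32001.

\bibitem[CKM17]{CKM}
O.~Chodosh, D.~Ketover, and D.~Maximo, \emph{Minimal hypersurfaces with bounded index}, Invent. Math. \textbf{209} (2017), 617--664.

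\bibitem[Ede24]{Edelen}
N.~Edelen, \emph{Degeneration of 7-dimensional minimal hypersurfaces which are stable or have a bounded index}, Arch. Ration. Mech. Anal. \textbf{248} (2024).

\bibitem[ES23]{ES}
N.~Edelen and L.~Spolaor, \emph{Regularity of minimal surfaces near quadratic cones}, Ann. of Math. \textbf{198} (2023), 1013--1046.

\bibitem[ES24]{ESz}
N.~Edelen and G.~Sz\'ekelyhidi, \emph{A Liouville-type theorem for cylindrical cones}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem[FCS80]{FCS}
D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

\bibitem[Fra66]{Frankel}
T.~Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. \textbf{83} (1966), 68--73.

\bibitem[Giu84]{Giusti}
E.~Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.

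\bibitem[HS85]{HS}
R.~Hardt and L.~Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985), 102--129.

\bibitem[HW26]{HW}
H.~Hong and G.~Wang, \emph{Stable minimal hypersurfaces in positively curved $4$-manifolds}, 2026, arXiv:2608.22261.

\bibitem[Law72]{Lawson}
H.~B. Lawson, Jr., \emph{The equivariant Plateau problem and interior regularity}, Trans. Amer. Math. Soc. \textbf{173} (1972), 231--249.

\bibitem[Lin87]{Lin}
F.-H. Lin, \emph{Minimality and stability of minimal hypersurfaces}, Bull. Austral. Math. Soc. \textbf{36} (1987), 209--214.

\bibitem[Sha17]{Sharp}
B.~Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. \textbf{106} (2017), 317--339.

\bibitem[Sim87]{SimonMP}
L.~Simon, \emph{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. \textbf{26} (1987), 327--335.

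\bibitem[Sim23]{SimonK}
L.~Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. \textbf{197} (2023), 1205--1234.

\bibitem[Son23]{Song}
A.~Song, \emph{Morse index, Betti numbers, and singular set of bounded area minimal hypersurfaces}, Duke Math. J. \textbf{172} (2023); arXiv:1911.09166.

\bibitem[SW89]{SW}
B.~Solomon and B.~White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. \textbf{38} (1989), 683--691.

\bibitem[Sz\'e21]{Sz}
G.~Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, 2021, arXiv:2107.14786.

\bibitem[Whi10]{White}
B.~White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. \textbf{18} (2010), 421--432.

\end{thebibliography}

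\end{document}
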